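\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lp}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Cs}{C_{\#}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Piecewise hyperbolic maps without transversality]{Sharp spectral bounds for piecewise hyperbolic maps without transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

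\begin{abstract}
We bound the essential spectral radius of weighted transfer operators of piecewise $C^{1+\alpha}$ cone hyperbolic maps in any dimension. No smooth invariant distribution, no bunching and no transversality of the singularities are assumed. For piecewise $C^2$ maps with Jacobian one, subexponential complexity, hyperbolicity constant $\lambda$ and $C^{1+\gamma}$ singular hypersurfaces, the bound is $\lambda^{-(1+\gamma)/(3+\gamma)}$. We show that this exponent is optimal for every $\gamma\in[0,1]$. Finiteness and exponential mixing of physical measures follow. The proof rests on a renewal equation for correlation functions.
\end{abstract}
\maketitle

A piecewise hyperbolic map expands and contracts like an Anosov diffeomorphism, but it is cut along finitely many hypersurfaces. Its statistical properties can be read from the spectrum of transfer operators on spaces of distributions, and one wants the essential spectral radius to be as small as possible. For a volume preserving $C^{1+\alpha}$ Anosov diffeomorphism with hyperbolicity constant $\lambda$, the reference value is $\lambda^{-\alpha/2}$. It comes from the work of Kitaev \cite{Ki} and Baladi--Tsujii \cite{BT}.

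In the presence of singularities, exponential mixing was proved by Young \cite{Yo} on surfaces and by Chernov \cite{Ch} in higher dimensions. Demers and Liverani \cite{DL} built a Banach space in dimension two. Baladi and Gou\"ezel \cite{BG1} bounded the essential spectral radius in any dimension for maps with a $C^{1+\alpha}$ stable distribution, and in \cite{BG2} they replaced this assumption with a bunching condition. Further spaces were proposed by Baladi \cite{Ba1,Ba2}; the difficulty in applying them to piecewise hyperbolic maps is described in \cite[\S1.3]{BC}. All these results need some transversality between the singularities and the stable or unstable directions. In the volume preserving case, the main theorems of \cite{BG1,BG2} give at best $\lambda^{-1/3}$. The value $\lambda^{-1/2}$ is reached in \cite{BG1} when both distributions are smooth, and it is suggested there that it may be optimal for piecewise linear maps.

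In this paper we remove the smooth distribution, the bunching and the transversality. If the singular hypersurfaces are as regular as the map, we obtain the same exponents as in the smooth case. If they are rougher, there is a loss, which we determine: for piecewise $C^2$ maps with Jacobian one, the optimal exponent goes from $1/2$ for $C^2$ hypersurfaces down to $1/3$ for $C^1$ hypersurfaces. Transversality to either one of the two cones restores the exponent $1/2$. Our examples also confirm that $1/2$ is the optimal exponent for piecewise linear maps. (For lower bounds in the piecewise expanding case, see \cite{BCJ,BCC}.)

We do not start from a norm. We write correlation functions as sums over symbolic paths, in the mixed coordinates used by Rugh \cite{Ru} and Kitaev \cite{Ki}. We then expand each weight into terms of finite range, as in Sinai's treatment of Gibbs measures \cite{Si} and in polymer expansions. Cutting at the times which no long term crosses gives a finite renewal equation, in the spirit of \cite{Yo,Sa}, and the Banach space is built from this equation. The estimates use growth lemmas, as in \cite{Yo,Ch}, and the passage to a high iterate at a small scale, as in \cite{BG1}. The main new point is the treatment of tangencies in Subsection~\ref{tangent}: what a tangency fails to gain in the future is recovered from a margin in the past.

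The method has a price. Our spaces depend on the map and on the weight, whereas those of \cite{BG1} are classical. One range of parameters of \cite{BG1} is not recovered (Remark~\ref{compare}). Derivatives must be bounded, so billiards are not covered.

Section~\ref{stat} contains the statements, and Section~\ref{ex} the examples proving optimality. Section~\ref{space} constructs the Banach space from the renewal equation. Section~\ref{model} sets up the symbolic model, and Section~\ref{main} proves the renewal equation. Physical measures are treated in Appendix~\ref{srb}.

\section{Statements}\label{stat}

We write $p'$ for the exponent conjugate to $p\in[1,\infty]$. The symbol $C^{1+0}$ means $C^1$, and $C^{1+1}$ means that the derivative is Lipschitz. Hypersurfaces may have a boundary.

\subsection{The setting}
Let $X$ be a closed riemannian manifold of dimension $d=d_u+d_s$, with $d_u,d_s\ge1$. Let $X_0\subset X$ be compact, of positive measure.

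\begin{definition}\label{defmap}
Let $\alpha\in(0,1]$ and $\gamma\in[0,\alpha]$. A measurable map $T:X_0\to X_0$ is \emph{piecewise $C^{1+\alpha}$ cone hyperbolic, with $C^{1+\gamma}$ boundaries}, if there are $\lambda>1$ and disjoint open sets $O_1,\dots,O_I\subset X_0$ with the following properties.
\begin{itemize}
\item The $O_i$ cover almost all of $X_0$, and each $\partial O_i$ is contained in finitely many compact $C^{1+\gamma}$ hypersurfaces.
\item $T|_{O_i}$ extends to a $C^{1+\alpha}$ diffeomorphism $T_i$ from a neighborhood of $\overline{O_i}$ onto its image.
\item There are closed subsets $C^u_i$, $C^s_i$ of the tangent bundle over $\overline{O_i}$, invariant under scalar multiplication. Their fibers meet only at $0$, and contain subspaces of dimension $d_u$ and $d_s$ respectively.
\item If $x\in\overline{O_i}$ and $T_ix\in\overline{O_j}$, then $DT_i(x)$ sends $C^u_i(x)$ into $C^u_j(T_ix)$, and $DT_i(x)^{-1}$ sends $C^s_j(T_ix)$ into $C^s_i(x)$. Both maps expand the vectors of these cones by at least $\lambda$.
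\end{itemize}
\end{definition}

This includes the maps of \cite{BG2}, and those of \cite{BG1} with $d_u,d_s\geq 1$ (take $C^s_i=E^s$). For $\ii=(i_0,\dots,i_{n-1})$, let $O_\ii=\bigcap_{k<n}T^{-k}O_{i_k}$. As in \cite{BG1}, $D^b_n$ is the largest number of sets $\overline{O_\ii}$ with a common point, and $D^e_n$ is the same number for the sets $\overline{T^nO_\ii}$. For almost every $x$, let $\lambda_{u,n}(x)$ be the smallest expansion of $DT^n(x)$ on the unstable cone at $x$. Let $\lambda_{s,n}(x)^{-1}$ be the smallest expansion of $DT^n(x)^{-1}$ on the stable cone at $T^nx$.

\begin{definition}
A set $K\subset\overline{O_i}$ is \emph{$u$-transverse} if it is a finite union of compact sets $K'$, each lying in a $C^1$ hypersurface whose tangent space at any $x\in K'$ contains no $d_u$-dimensional subspace of $C^u_i(x)$. We define \emph{$s$-transverse} sets in the same way, using $d_s$ and $C^s_i$.
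\end{definition}

A hyperplane cannot contain two complementary subspaces, and both conditions on the tangent space are open. Hence one can always write
\begin{equation}\label{split}
\partial O_i=K^u_i\cup K^s_i,\qquad K^u_i\text{ $u$-transverse},\quad K^s_i\text{ $s$-transverse}.
\end{equation}

\subsection{The main spectral results}
Let $g$ be \emph{piecewise $C^\alpha$}, that is, $C^\alpha$ on each $O_i$. Put $g^{(n)}=\prod_{k<n}g\circ T^k$ and $\Lp_gu=\sum_i(1_{O_i}gu)\circ T_i^{-1}$.

\begin{definition}
A Banach space $\HH$, continuously embedded in the distributions supported in $X_0$, is \emph{admissible} if:
\begin{itemize}
\item it contains the piecewise $C^\alpha$ functions, and $\HH\cap L_\infty$ is dense in $\HH$;
\item $\Lp_g$ preserves $\HH\cap L_\infty$ and extends continuously to $\HH$;
\item so does multiplication by any piecewise $C^\alpha$ function $f$, with norm at most $C\max_i\|f\|_{C^\alpha(O_i)}$.
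\end{itemize}
We denote by $r(T,g)$ the infimum, over all admissible spaces, of the essential spectral radius of $\Lp_g$.
\end{definition}

For $t,s>0$, put $M_n=\max(\lambda_{u,n}^{-t},\lambda_{s,n}^{s})$ and
\[
R_p=\lim_{n\to\infty}\Bigl((D^b_n)^{1/p}(D^e_n)^{1/p'}\bigl\|g^{(n)}|\det DT^n|^{1/p}M_n\bigr\|_{L_\infty}\Bigr)^{1/n}.
\]
This limit and those below exist by submultiplicativity.

\begin{thm}[Spectral theorem without transversality]\label{thmA}
Let $T$ be as in Definition~\ref{defmap} and let $g$ be piecewise $C^\alpha$. Let $t,s>0$ satisfy
\[
t+s<\alpha,\qquad \tau:=t+s+\frac{1-\gamma}{1+\gamma}\min(t,s)<1 .
\]
Then $r(T,g)\le\max(R_1,R^*)$, where
\[
R^*=\lim_{n\to\infty}\Bigl(D^e_n\bigl\|g^{(n)}M_n\lambda_{s,n}^{1-\tau}\bigr\|_{L_\infty}\Bigr)^{1/n}\le R_\infty .
\]
\end{thm}

If $\gamma=\alpha$, the only condition is $t+s<\alpha$, since it gives $\tau<\alpha(3+\alpha)/(2+2\alpha)\le1$. The second theorem concerns a single value of $p$.

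\begin{thm}[Spectral theorem with a fixed exponent]\label{thmB}
Let $T$ be piecewise $C^{1+\alpha}$ cone hyperbolic with $C^1$ boundaries, let $g$ be piecewise $C^\alpha$, and let $p\in[1,\infty]$. Take
\begin{enumerate}
\item $\theta=\min(1/p,1/p')$, with no further assumption; or
\item $\theta=1/p$, if all the $\partial O_i$ are $u$-transverse; or
\item $\theta=1/p'$, if they are all $s$-transverse; or
\item $\theta=1$, if they are all both $u$-transverse and $s$-transverse.
\end{enumerate}
If $t,s>0$ and $t+s<\min(\alpha,\theta)$, then $r(T,g)\le R_p$.
\end{thm}

\begin{rmk}\label{compare}
The bounds in the main theorems of \cite{BG1,BG2} are both equal to $R_p$. (Our $s$ is $-(t+t_-)$ in \cite{BG1}.) They are proved under conditions which imply $t+s<\min(\alpha,1/p')$. Thus case (3) gives the bound of \cite{BG2} without bunching, on a larger range of parameters.

The bound in the main theorem of \cite{BG1} is recovered without smooth distribution in three situations: for $p\le2$, with no transversality, by case (1); for all $p$, if the boundaries are $s$-transverse, by case (3); and for all $p$, with no transversality, if $|\det DT|=1$ and the complexities are subexponential. The last claim follows from Theorem~\ref{thmA}, because \cite{BG1} requires $2t+s<\alpha$. We do not recover in general the remaining case, where $p>2$ and the boundaries are only weakly transverse in the sense of \cite{BG1}.
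\end{rmk}

\subsection{Optimal exponents}
Taking $t=s$ in the two theorems, we obtain the following.

\begin{cor}\label{cons}
Assume that $|\det DT|=1$ and that $D^b_n$, $D^e_n$ grow subexponentially. Then
\[
r(T,1)\le\max\bigl(\lambda^{-\alpha/2},\ \lambda^{-(1+\gamma)/(3+\gamma)}\bigr).
\]
If $\gamma=\alpha$, or if all boundaries are $u$-transverse, or if they are all $s$-transverse, then $r(T,1)\le\lambda^{-\alpha/2}$.
\end{cor}

\begin{thm}[Optimality]\label{opt}
Let $m\ge4$ be an integer and $\gamma\in[0,1]$. There are piecewise affine maps $T$ and $T'$, with derivative $\operatorname{diag}(m,1/m)$ and bounded complexities, such that:
\begin{enumerate}
\item $T$ has polygonal, $u$-transverse boundaries, and
\[
(1-1/m)\,m^{-1/2}\le r(T,1)\le m^{-1/2};
\]
\item $T'$ has $C^{1+\gamma}$ boundaries, and
\[
(1-1/m)\,m^{-(1+\gamma)/(3+\gamma)}\le r(T',1)\le m^{-(1+\gamma)/(3+\gamma)}.
\]
\end{enumerate}
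\end{thm}

In particular, the bound $\lambda^{-1/2}$ can fail when $\gamma<1$, even if both invariant distributions are constant.

\subsection{Physical measures}
\begin{cor}\label{phys}
Let $g=1/|\det DT|$, and assume that the bound in Theorem~\ref{thmA} or in Theorem~\ref{thmB} is smaller than $1$. Then $T$ has finitely many physical measures. They are invariant and ergodic, and their basins cover almost all of $X_0$. Each is the average of a finite cycle of probability measures which are exponentially mixing for an iterate of $T$ and $C^\alpha$ observables.

The assumption holds if $D^b_n$ grows subexponentially and either
\begin{enumerate}
\item all boundaries are $u$-transverse, or
\item $\lim\bigl(D^e_n\|\lambda_{s,n}/\det DT^n\|_{L_\infty}\bigr)^{1/n}<1$.
\end{enumerate}
\end{cor}

Condition (2) involves no transversality. When $D^e_n$ is subexponential, it holds as soon as $d_s=1$ or $|\det DT|\ge1$.

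\section{Examples}\label{ex}

We prove Theorem~\ref{opt}. The upper bounds come from Corollary~\ref{cons}. For the lower bounds, let $f$ and $\phi$ be smooth and put $c_n=\int\Lp_1^nf\cdot\phi$. Applying the resolvent on admissible spaces shows that $\sum c_nz^n$ is meromorphic for $|z|<1/r(T,1)$. We use the following obstruction.

\begin{lem}\label{series}
Suppose that $\sum c_nz^n$ has radius of convergence $1/\rho\in(0,\infty)$ and extends meromorphically to a larger disc. Then $\max_{0\le i<D}|c_{n+i}|^{1/n}\to\rho$ for some $D$.
\end{lem}
\begin{proof}
Subtracting principal parts gives $c_n=c_n'+O(\tilde\rho^{\,n})$ with $\tilde\rho<\rho$. Here $c'_n$ is a nonzero finite sum of terms $P(n)\zeta^n$, with $P$ a polynomial and $|\zeta|=\rho$. For suitable $D$, the vectors $(c'_n,\dots,c'_{n+D-1})$ form a nonzero orbit of a matrix whose eigenvalues all have modulus $\rho$.
\end{proof}

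In both examples $X_0$ consists of a few copies of a polygon, called sheets. The map acts by $(x,y)\mapsto(mx-k,(y+k)/m)$, where $k=\lfloor mx\rfloor$ is the \emph{current digit}, and may also change the sheet. An itinerary is determined by the initial sheet, the digits, and at most two binary decisions, so the complexities are bounded. We put $q=1-1/m$.

\subsection{A piecewise linear map}
Take three sheets $0,+,-$, each a copy of $\{0\le x\le1,\ -1-x\le y\le2+x\}$. Let $y_*=\sum_{k\ge1}m^{-2^k}$. A point changes sheet only if it is on sheet $0$ and its digit is $0$. It then goes to sheet $+$ if $mx<y-y_*$, and to sheet $-$ otherwise. No boundary segment is horizontal.

Write $\E(x)=e^{2\pi\sqrt{-1}x}$. Let $f_0$ be smooth and supported in $(1/m,2/m)$, with $\int f_0\E\ne0$. Put $f=f_0(y)-f_0(y-1/m)$ on sheet $0$ and $\phi=\E(x)$ on sheet $+$; both vanish on the other sheets. Then $\int f\,dy=0$, and $\int f(y)\E(m^ry)\,dy=0$ for $r\ge1$.

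Consider the orbits which leave sheet $0$ at time $b$, and write $n=a+b+1$. At time $b$ their height is $m^{-b}(k+y)\in(1/m,1)$, where $k$ has $b$ digits, all nonzero. Integrating in $x$ gives
\[
c_n=\sum_{a+b+1=n}\frac{\E(-m^ay_*)\,F_{a,b}}{2\pi\sqrt{-1}\,m^{a+1}},\qquad
F_{a,b}=m^{-b}\sum_k\int f(y)\E\bigl(m^{a-b}(k+y)\bigr)\,dy.
\]
We have $F_{a,b}=0$ for $a>b$, and $F_{a,b}=q^aF_{0,b-a}$ for $a\le b$. Therefore
\[
\sum_nc_nz^n=\frac{z}{2\pi\sqrt{-1}\,m}\Bigl(\sum_{r\geq0}F_{0,r}z^r\Bigr)\Bigl(\sum_{a\geq0}\E(-m^ay_*)\,(qz^2/m)^a\Bigr).
\]
The first series is holomorphic and not identically zero for $|z|<m$, since $F_{0,r}=O(m^{-r})$ and $F_{0,0}\neq0$. The bounded sequence $\E(-m^ay_*)-1$ does not tend to $0$ along $a=2^k-1$, but it is $O(m^{-a/3})$ for $2^k\le a\le3\cdot2^{k-1}$. By Lemma~\ref{series}, $\sum\E(-m^ay_*)w^a$ is not meromorphic in any disc of radius greater than $1$. Hence $r(T,1)\ge(q/m)^{1/2}$, which proves (1).

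\subsection{Oscillating boundaries}
Let $f:\R\to[0,1]$ be smooth, supported in $(0,1/m)$, and equal to $1$ on some interval. For $b\ge0$, let $f_b(y)=f(m^by\bmod1)$ if the first $b$ digits of $y\in[0,1]$ in base $m$ are nonzero, and $f_b(y)=0$ otherwise. These functions are smooth, have disjoint supports, and satisfy $\int f_b=q^b\int f$. With $\mathcal N=\{k!:k\ge m\}$, the function
\[
\psi=\sum_{b\in\mathcal N}b^{-1}m^{-(1+\gamma)b}f_b
\]
is therefore $C^{1+\gamma}$.

Take four copies of the unit square. A point stays on sheet $1$ while its digit is nonzero; it then goes to sheet $2$ if $x<\psi(y)$, and to sheet $4$ otherwise. It stays on sheet $2$ while its digit is zero; it then goes to sheet $3$ if $y<\psi(x)$, and to sheet $4$ otherwise. It stays on sheet $3$ while its digit is nonzero, and then goes to sheet $4$, where it remains. This defines $T'$.

Use the observables $f(y)$ on sheet $1$ and $f(x)$ on sheet $3$. A contributing orbit reads $b$ nonzero digits, then $r$ zeros, then $a$ nonzero digits, with $a,r\ge1$. If it leaves sheet $1$ at $(m^{-r}x,y)$, it leaves sheet $2$ at $(x,m^{-r}y)$. Hence
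\[
c_n=\sum_{a+b+r=n}m^{-r}\iint f_a(x)f_b(y)\,1_{\{x<m^r\psi(y),\ y<m^r\psi(x)\}}\,dx\,dy .
\]
A term vanishes unless $a,b\in\mathcal N$. In that case $x,y\ge1/m$, so a nonzero term also has $r\ge(1+\gamma)\max(a,b)$. Put $\kappa=(1+\gamma)/(3+\gamma)$ and $\rho=m^{-\kappa}q^{1-\kappa}$. Nonzero terms have $r\ge\kappa n$, so $c_n\le n^2\rho^n$.

Conversely, take $a=b\in\mathcal N$ and $r=\lceil(1+\gamma)b+\log_mb\rceil$. Both inequalities hold almost everywhere on $\{f_b(x)=f_b(y)=1\}$, so this term is $\rho^{n+o(n)}$. The radius of convergence is thus $1/\rho$. But for $10\,k!\le n\le(k+1)!$ we have $a,b\le k!$, whence $c_n\le n^2m^{-4n/5}$. Since $m^{-4/5}<qm^{-1/2}\le\rho$, Lemma~\ref{series} gives $r(T',1)\ge\rho\ge qm^{-\kappa}$. This proves (2). \qed

\section{From a renewal equation to a Banach space}\label{space}

\subsection{An algebra of test functions}
For each $i$, we fix a finite set $\Phi_i$ of Lipschitz functions on $X$ whose zero sets cover $\partial O_i$.

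For Theorem~\ref{thmA}, we take $C^{1+\gamma}$ functions having $0$ as a regular value. This is possible because a small piece of a hypersurface lies in a closed hypersurface bounding a ball.

For Theorem~\ref{thmB}, we set $\gamma=0$. We take the distances to the nonempty sets $K^u_i$, $K^s_i$ of \eqref{split}, and call these functions of \emph{type $u$} and \emph{type $s$}. We choose $K^s_i=\emptyset$ in case (2), $K^u_i=\emptyset$ in case (3), and $K^u_i=K^s_i=\partial O_i$ in case (4).

In all cases $\int_X|\varphi|^{-\beta}<\infty$ for $\varphi\in\Phi_i$ and $\beta<1$. Let $O_i'$ be the part of $O_i$ where no $\varphi\in\Phi_i$ vanishes. Let $\Al$ be the space of bounded functions $f$ on $\bigcup O_i'$ such that
\[
|f(x)-f(y)|\le[f]\Bigl(\dist(x,y)+\sum_{\varphi\in\Phi_i}\Bigl|\frac{\varphi(y)}{\varphi(x)}-1\Bigr|\Bigr)^\alpha\qquad(x,y\in O_i').
\]
With the norm $\sup|f|+[f]$, where $[f]$ is the best constant, $\Al$ is a Banach algebra and $\|1\|=1$. It contains the piecewise $C^\alpha$ functions, in particular $G=g|\det DT|$.

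Write $\phi_k\rightharpoonup\phi$ if $\phi_k$ is bounded in $\Al$ and tends to $\phi\in\Al$ almost everywhere on $X_0$. Let $\chi(x)=\min(1,(x-1)^+)$. Define $\chi_k=\prod_{\varphi\in\Phi_i}\chi(k|\varphi|)$ on $O_i$, and $\chi_k=0$ elsewhere. This function is Lipschitz on $X$, and $\chi_k\rightharpoonup1$. For $\phi\in\Al$, the functions $\chi_k\phi$ are $C^\alpha$ on $X$ and $\chi_k\phi\rightharpoonup\phi$. Also, any $C^\alpha$ function is the $\rightharpoonup$ limit of its mollifications. Consequently:
\begin{equation}\label{determine}
\text{a $\rightharpoonup$-continuous linear form on $\Al$ which vanishes on $C^\infty(X)$ is zero.}
\end{equation}

\subsection{The renewal equation}
For $f_1,\dots,f_n\in\Al$, put
\[
\Lambda_n(f_1,\dots,f_n)=\int f_n\,\Lp_g\bigl(f_{n-1}\cdots\Lp_g(f_1)\bigr)=\int f_n\circ T^{n-1}\prod_{k<n}(f_kG)\circ T^{k-1}.
\]

\begin{prop}\label{renewal}
Let $\rho$ be larger than the bound in Theorem~\ref{thmA} or Theorem~\ref{thmB}. There are a finite set $\Sigma$ and $n$-linear forms $K_n^{\sigma,\sigma'}$ on $\Al$ of norm $O(\rho^n)$, for $n\ge1$, $\sigma\in\Sigma\cup\{\inn\}$ and $\sigma'\in\Sigma\cup\{\out\}$, such that
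\[
\Lambda_n=\sum_{k\ge0}\ \sum_{\sigma_1,\dots,\sigma_k\in\Sigma}\ \sum_{n_0+\dots+n_k=n}K_{n_0}^{\inn,\sigma_1}\otimes K_{n_1}^{\sigma_1,\sigma_2}\otimes\dots\otimes K_{n_k}^{\sigma_k,\out}.
\]
The term $k=0$ is $K_n^{\inn,\out}$.
\end{prop}

The proof occupies Sections~\ref{model} and~\ref{main}. The two spectral theorems follow from it and from the next lemma.

\begin{lem}\label{banach}
In the situation of Proposition~\ref{renewal}, there is an admissible space $\HH$ on which the essential spectral radius of $\Lp_g$ is at most $\rho$. Its elements extend to $\rightharpoonup$-continuous linear forms on $\Al$.
\end{lem}
\begin{proof}
Let $\BB$ be the Banach space of families $b=(b^{\sigma'}_n)$, where $n\ge1$, $\sigma'\in\Sigma\cup\{\out\}$ and $b_n^{\sigma'}$ is an $n$-linear form on $\Al$, with norm $\sup\rho^{-n}\|b_n^{\sigma'}\|$. Each $K^\sigma=(K_n^{\sigma,\sigma'})_{n,\sigma'}$ belongs to $\BB$. Define
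\begin{align*}
(\MM b)^{\sigma'}_n(f_1,\dots,f_n)&=b^{\sigma'}_{n+1}(1,f_1,\dots,f_n)+\sum_{\sigma\in\Sigma}b_1^\sigma(1)K_n^{\sigma,\sigma'}(f_1,\dots,f_n),\\
(P_fb)^{\sigma'}_n(f_1,\dots,f_n)&=b^{\sigma'}_n(ff_1,f_2,\dots,f_n),
\end{align*}
and $\pi b=b_1^{\out}\in\Al'$. Then $\|P_f\|\le\|f\|$, and $\MM$ is the sum of an operator of norm at most $\rho$ and an operator of finite rank.

Let $\BB_0$ be the closed span of the elements $b=P_{f_n}\MM P_{f_{n-1}}\cdots\MM P_{f_1}K^{\inn}$. It is invariant under $\MM$ and all $P_f$. For such an element, the renewal equation says that $\pi b$ is integration against the bounded function $f_n\Lp_g(f_{n-1}\cdots\Lp_gf_1)$. By density, for every $b\in\BB_0$ the form $\pi b$ is $\rightharpoonup$-continuous, and
\begin{equation}\label{intertwine}
\pi(\MM b)(\phi)=\pi b(G\cdot\phi\circ T),\qquad\pi(P_fb)(\phi)=\pi b(f\phi)\qquad(\phi\in C^\infty(X)).
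\end{equation}

Let $\HH=\BB_0/(\BB_0\cap\ker\pi)$. By \eqref{determine}, $\pi$ embeds $\HH$ in the distributions. By \eqref{determine} and \eqref{intertwine}, $\MM$ and $P_f$ pass to the quotient. If an element of $\HH$ is, as a distribution, a bounded function $u$, then it acts on all of $\Al$ by integration against $u$, again by \eqref{determine}. Its images are therefore $\Lp_gu$ and $fu$. So $\HH$ is admissible.

The image under $\MM^n$ of the unit ball of $\BB_0$ is covered by finitely many balls of $\BB$ of radius $2\rho^n$, hence by finitely many balls of $\BB_0$ of radius $4\rho^n$. This property passes to the quotient. Nussbaum's formula \cite{Nu} states that the essential spectral radius is the exponential growth rate of the infimum of such covering radii, so it is at most $\rho$.
\end{proof}

\section{A symbolic model}\label{model}

Fix $\rho_1<\rho$, still larger than the bound to be proved. We shall choose, in this order, a large integer $N$, small numbers $\epsilon$, $\delta$, $\epsilon_1$, and a large integer $M$. Constants $\Cs$ depend on none of these choices. Constants $C$ may depend on all of them except $M$, but never on the length of the orbits. The symbol $o(1)$ refers to $\delta\to0$ with $N$ fixed.

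We use the maximum norm on $\R^d=\R^{d_u}\times\R^{d_s}$. Its unit ball is $B=B^u\times B^s$, and its points are written $(\xi,\eta)$.

\subsection{Tiles}
Take a finite smooth partition of unity $(\psi_\zeta)$ on $X$, with supports of diameter at most $\delta$, such that a ball of radius $R\delta\ge\delta$ meets at most $\Cs R^d$ supports. A \emph{tile} is a pair $v=(\zeta,\ii)$, with $\ii=(i_0,\dots,i_N)$, for which $Y_v=\{\psi_\zeta>0\}\cap O_\ii$ is nonempty. Put $\psi_v=\psi_\zeta1_{O_\ii}$, $T_v^k=T_{i_{k-1}}\circ\dots\circ T_{i_0}$ and $T_v=T_v^N$. We write $v\to v'$ if $T_vY_v$ meets $Y_{v'}$.

Pick $z_v\in Y_v$ outside the null sets on which the essential bounds defining $R_p$ and $R^*$ fail. Let $E^u_v$ be a $d_u$-dimensional subspace of the unstable cone at $z_v$. Let $E^s_v$ be the preimage under $DT_v(z_v)$ of a $d_s$-dimensional subspace of the stable cone at $T_vz_v$. Let $J^u_v$, $J^s_v$ be the Jacobians of $DT_v(z_v)$ on these two spaces. Their product equals $|\det DT_v(z_v)|$ up to a factor $\Cs^{\pm1}$.

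\begin{lem}\label{charts}
If $N$ is large and $\delta$ is small, there are charts $\kappa_v$ such that the \emph{box} $\kappa_v^{-1}(B)$ contains $Y_v$ and has diameter at most $\Cs\delta$, and such that the following holds. For $v\to v'$, there is a $C^{1+\alpha}$ map $(P,Q):B\to B$ such that, for points of $B$,
\[
\kappa_{v'}T_v\kappa_v^{-1}(\xi,\eta)=(\xi',\eta')\iff\xi=P(\xi',\eta)\text{ and }\eta'=Q(\xi',\eta).
\]
Its partial derivatives satisfy
\[
\|P_1\|\le\mu_v/2,\qquad\|Q_2\|\le\nu_v/2,\qquad\|P_2\|,\|Q_1\|\le1/4,
\]
where $\mu_v=\Cs/\lambda_{u,N}(z_v)$ and $\nu_v=\Cs\lambda_{s,N}(z_v)$ are at most $1/4$. Moreover, $J^u_v|\det P_1|$ and $|\det Q_2|/J^s_v$ lie between $\Cs^{-1}$ and $\Cs$.
\end{lem}
\begin{proof}
Take the exponential chart at $z_v$. Compose it with the linear map which sends $E^u_v$ and $E^s_v$ to the two factors of $\R^d$, by similarities of ratios $(A\delta)^{-1}$ and $(A^2\delta)^{-1}$. Here $A$ is a large constant independent of $N$, so that $\kappa_v(Y_v)\subset B/8$. The derivative of $F=\kappa_{v'}T_v\kappa_v^{-1}$ is constant on $2B$ up to $o(1)$, and $F|_B$ extends to $\R^d$ with the same property. It is therefore enough to check the estimates, with some room, for $DF(0)$. The inverse function theorem then defines $P$ and $Q$ on $\R^d$.

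Let $L=DT_v(z_v)$. The points $T_vz_v$ and $z_{v'}$ lie in $O_{i_N}$, at distance $o(1)$. By compactness, each of $LE^u_v$, $E^u_{v'}$ makes an angle at least $\Cs^{-1}$ with each of $LE^s_v$, $E^s_{v'}$. Vectors of $E^u_v$ are expanded by at least $\lambda_{u,N}$ and land in $LE^u_v$, whose slope in the chart $\kappa_{v'}$ is at most $\Cs/A$. This gives the claims on $P_1$ and $Q_1$.

Now decompose a unit vector of $E^s_{v'}$ along $LE^u_v\oplus LE^s_v$. Its preimage has a component of size at most $\Cs/\lambda_{u,N}$ in $E^u_v$, and of size at least $1/(\Cs\lambda_{s,N})$ in $E^s_v$. This gives the claims on $Q_2$, and $\|P_2\|\le\Cs A\lambda^{-2N}$. Finally, $F$ sends some point of $B/8$ into $B/8$, so the derivative bounds imply $(P,Q)(B)\subset B$.
\end{proof}

\subsection{Orbits and leaves}
A \emph{path} is a sequence of tiles $\omega_l\to\dots\to\omega_r$. An \emph{orbit} along it is a sequence $x_j=(\xi_j,\eta_j)\in B$ related by the maps of Lemma~\ref{charts}. By the contraction principle, there is exactly one orbit with prescribed \emph{boundary values} $(\xi_r,\eta_l)\in B$. We identify $x_j$ with $\kappa_{\omega_j}^{-1}x_j$. We write $\mu_{[i,j)}=\prod_{i\le k<j}\mu_{\omega_k}$, and likewise for other functions of the tiles.

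Compare two orbits along the same path. By Lemma~\ref{charts}, the inequality $|\Delta\eta_j|\le|\Delta\xi_j|$ persists at time $j+1$ and implies $|\Delta\xi_j|\le\mu_{\omega_j}|\Delta\xi_{j+1}|$. The symmetric statement holds backwards. Hence
\begin{equation}\label{close}
|x_j-\tilde x_j|\le2\max(\mu_{[j,r)},\nu_{[l,j)}).
\end{equation}
The first term can be dropped if $\xi_r=\tilde\xi_r$, and the second if $\eta_l=\tilde\eta_l$.

The graph of a linear map $\Gamma^u_j:\R^{d_u}\to\R^{d_s}$ of norm at most $1/2$, called a \emph{slope}, is sent by the derivative to the graph of the slope
\[
\Gamma^u_{j+1}=Q_1+Q_2\Gamma^u_j(1-P_2\Gamma^u_j)^{-1}P_1 .
\]
Along this graph, the Jacobian of $\xi_{j+1}\mapsto\xi_j$ is $\Jac_j=|\det((1-P_2\Gamma^u_j)^{-1}P_1)|$. It equals $1/J^u_{\omega_j}$ up to a factor $\Cs^{\pm1}$. The recursion is $\mu_{\omega_j}\nu_{\omega_j}$-Lipschitz in the slope and $\alpha$-H\"older in $x_j$. So for two orbits with slopes,
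\begin{equation}\label{slopes}
\|\Gamma^u_j-\tilde\Gamma^u_j\|\le(\mu\nu)_{[l,j)}\|\Gamma^u_l-\tilde\Gamma^u_l\|+C\sum_{l\le i<j}(\mu\nu)_{[i,j)}|x_i-\tilde x_i|^\alpha .
\end{equation}
Stable slopes $\Gamma^s_j:\R^{d_s}\to\R^{d_u}$ propagate backwards in the same way.

Fix a path $\omega_0,\dots,\omega_j$ and $\eta_0$. As $\xi_j$ ranges over $B^u$, the point $x_j$ describes the \emph{unstable leaf} $W^u_j$. This is a graph over $B^u$, whose derivative is the slope $\Gamma^u_j$ issued from $\Gamma^u_0=0$. On a leaf we have $|x_i-\tilde x_i|\le|x_j-\tilde x_j|$ for $i\le j$, so the leaves are uniformly $C^{1+\alpha}$ by \eqref{slopes}. A path $\omega_j,\dots,\omega_n$ and a value $\xi_n$ define a \emph{stable leaf} $W^s_j$ similarly. We integrate on leaves with respect to $d\xi_j$ or $d\eta_j$.

\subsection{Sums over paths}
Put $w^+_v=1/(D^b_NJ^u_v)$ and $w^-_v=J^s_v/D^e_N$.

\begin{lem}\label{sums}
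Let $\delta$ be small and let $\Psi\ge0$ be measurable. If $\eta_0$ and $\omega_0,\dots,\omega_j$ are fixed, then for $k\ge j$
\[
\sum_{\omega_{j+1},\dots,\omega_k}w^+_{[j,k)}\int_{B^u}\Psi(x_j)\,d\xi_k\le\Cs^{k-j}\int_{W^u_j}\Psi .
\]
If $\xi_n$ and $\omega_j,\dots,\omega_n$ are fixed, then for $i\le j$
\[
\sum_{\omega_i,\dots,\omega_{j-1}}w^-_{[i,j)}\int_{B^s}\Psi(x_j)\,d\eta_i\le\Cs^{j-i}\int_{W^s_j}\Psi .
\]
\end{lem}
\begin{proof}
By compactness, a small enough ball meets at most $D^b_N$ sets $\overline{O_\ii}$ and at most $D^e_N$ sets $\overline{T^NO_\ii}$, with $\ii$ of length $N$. So for small $\delta$, a point of $X$ belongs to at most $\Cs D^b_N$ boxes, and to at most $\Cs D^e_N$ images $T_v\kappa_v^{-1}(B)$.

For each continuation $\omega_{j+1},\dots,\omega_k$, the map $\xi_k\mapsto x_j\in W^u_j$ is injective, with Jacobian at least $\Cs^{j-k}/J^u_{[j,k)}$. A given point of $W^u_j$ is attained for at most $(\Cs D^b_N)^{k-j}$ continuations, since the box of $\omega_{i+1}$ must contain $T_{\omega_i}x_i$. This proves the first inequality. The second is symmetric.
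\end{proof}

For $v=(\zeta,\ii)$, let $\Phi_v$ consist of the functions $\varphi\circ T^k_v\circ\kappa_v^{-1}$ on $B$, with $0\le k\le N$ and $\varphi\in\Phi_{i_k}$. We multiply them by a positive constant so that their suprema and Lipschitz constants are at most $1$. They satisfy $\int_B|\varphi|^{-\beta}\le C$ for any fixed $\beta<1$. The next lemma is needed only for Theorem~\ref{thmB}.

\begin{lem}\label{trans}
Let $\beta<1$, let $N$ be large and $\delta$ small. If $\varphi\in\Phi_{\omega_j}$ has type $u$, then $\int_{W^u_j}|\varphi|^{-\beta}\le C$ for every unstable leaf. The same holds for type $s$ and stable leaves.
\end{lem}
\begin{proof}
Let $v=\omega_j$, and let $\mathcal G^u_i$ be the compact set of $d_u$-planes contained in $C^u_i$. We claim that, for any $\epsilon_0>0$, the tangent planes of $T_v^kW^u_j$ are $\epsilon_0$-close to $\mathcal G^u_{i_k}$ for all $0\le k\le N$, once $N$ is large and $\delta$ is small.

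The tangent planes of $W^u_j$ are uniformly transverse to $E^s_v$. Their images at step $k$ are thus within $\Cs\lambda^{-2k}+o(1)$ of $DT^k_v(z_v)E^u_v\in\mathcal G^u_{i_k}$. This proves the claim for $k\ge k_0(\epsilon_0)$. The same estimate for the previous tile, with $k=N$, shows that the tangent planes of $W^u_j$ are as close to $\mathcal G^u_{i_0}$ as we wish; for $j=0$ this is immediate. Continuity and invariance of the cones then give the claim for the boundedly many values $k<k_0$.

For stable leaves we argue backwards from $W^s_{j+1}\supset T_vW^s_j$, whose tangent planes are uniformly transverse to $DT_v(z_v)E^u_v$. For $j=n$ the leaf is vertical, and its images are tangent to $DT^k_v(z_v)E^s_v$ up to $o(1)$.

If $\epsilon_0$ is small, $T^k_vW^u_j$ is therefore uniformly transverse, near $K^u_{i_k}$, to the hypersurfaces containing this set. As the leaves are uniformly $C^{1+\alpha}$, Fubini's theorem shows that $\{|\varphi|<r\}$ has measure at most $Cr$ in $W^u_j$. The lemma follows.
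\end{proof}

\section{Proof of the main theorems}\label{main}

It remains to prove Proposition~\ref{renewal}. Group the arguments of $\Lambda$ into packets of $N$, the last packet having between $1$ and $N$ elements. Assume that all arguments have norm at most $1$. Then $\Lambda$ takes the form $\int\prod_{j=0}^nF_j\circ T^{Nj}$, where $F_j$ is multilinear in the $j$-th packet, and $|F_j|\le|G^{(N)}|$ for $j<n$. Inserting $\sum_v\psi_v=1$ at each time $Nj$ and changing variables, we obtain
\begin{equation}\label{formula}
\Lambda=\sum_{\omega_0\to\dots\to\omega_n}\int_B\ \prod_{j=0}^nH_j\,d\xi\,d\eta,\qquad H_j=(\psi_{\omega_j}F_j)(x_j)\,\Jac_j .
\end{equation}
Here the orbit has boundary values $(\xi_n,\eta_0)=(\xi,\eta)$ and slopes $\Gamma^u_0=0$, $\Gamma^s_n=0$. We set $\Jac_n=1$, and we include in $H_0$ the density of the volume in the chart. We call $(\omega,\xi,\eta)$ a \emph{configuration}. Put
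\[
w_v=\frac{|G^{(N)}(z_v)|+\epsilon}{J^u_v},\qquad\tilde w_v=w_v\max(\mu_v^t,\nu_v^s).
\]
For small $\delta$, we have $|H_j|\le\Cs w_{\omega_j}$ when $0<j<n$.

\subsection{Expansion of the weights}
The factor $H_j$ depends on the whole configuration. We first find an interval of time around $j$ which determines it up to a small error.

Let $\ell_u$ and $\ell_s$ be the measures on $\R$ with densities $-\log\mu_{\omega_i}$ and $-\log\nu_{\omega_i}$ on $[i,i+1)$ for $0\le i<n$, and with density $1$ elsewhere. All densities lie in $[1,C]$. Let $I_j(a,b)=[l,r]$ be defined by $\ell_u[j,r]=a$ and $\ell_s[l,j]=b$. The \emph{data} on this interval are the tiles with index in $[\lfloor l\rfloor,\lceil r\rceil]\cap[0,n]$, together with $\eta$ if $l<0$, and $\xi$ if $r>n$.

Consider all orbits with slopes along this subpath. We impose $\eta_0=\eta$, $\Gamma^u_0=0$ if $l<0$, and $\xi_n=\xi$, $\Gamma^s_n=0$ if $r>n$. The other boundary values and boundary slopes are free. The resulting triples $(x_j,\Gamma^u_j,\Gamma^s_j)$ form the \emph{cylinder} $\Cyl_j(a,b)$. Its \emph{reference element} is obtained by setting the free parameters to $0$. Cylinders are connected, decrease as $a$ and $b$ increase, and contain the true triple. By \eqref{close} and \eqref{slopes}, on $\Cyl_j(a,b)$,
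\begin{equation}\label{diam}
x_j\text{ varies by at most }2e^{-\min(a,b)},\quad\text{the slopes by at most }Ce^{-\alpha\min(a,b)}.
\end{equation}
(In \eqref{slopes}, use $|x_i-\tilde x_i|\le2e^{-\min(a,b)}/\nu_{[i,j)}$.)

Let $\varphi\in\Phi_{\omega_j}$. If $\gamma>0$, let $q^u=\|d\varphi(x_j)\circ(\mathrm{Id},\Gamma^u_j)\|$ and $q^s=\|d\varphi(x_j)\circ(\Gamma^s_j,\mathrm{Id})\|$; both are at most $1$. If $\gamma=0$, let $q^u=q^s=0$. Evaluating at the reference element of $\Cyl_j(a,b)$, put
\[
o^+=(q^u+e^{-\gamma a})e^{-a},\qquad o^-=(q^s+e^{-\gamma b})e^{-b}.
\]
For $m\ge0$, we claim that
\begin{equation}\label{osc}
\varphi\text{ varies by at most }Ce^{-m}\max(o^+,o^-)\text{ on }\Cyl_j(a+m,b+m).
\end{equation}
For $\gamma=0$ this is \eqref{diam}. For $\gamma>0$, changing the two boundary values one after the other changes $\varphi$ by at most $2e^{-m}(e^{-a}\sup q^u+e^{-b}\sup q^s)$, with suprema over $\Cyl_j(a,b)$. By \eqref{diam}, these suprema exceed the reference values by at most $Ce^{-\gamma\min(a,b)}$, and \eqref{osc} follows.

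Now run the following \emph{stopping procedure}. Start with $a=b=\log(1/\epsilon_1)$. Stop if $\max(o^+,o^-)\le\epsilon_1|\varphi|$ at the reference element. Otherwise, add $1$ to $a$ if $o^+\ge o^-$, add $1$ to $b$ if not, and repeat. If the procedure never stops, both $a$ and $b$ tend to infinity and $\varphi(x_j)=0$. So it stops for almost every configuration.

The outcome is controlled by the true values $\bar\varphi=|\varphi(x_j)|$, $\bar q^u$ and $\bar q^s$. Define $a^\circ,b^\circ\ge0$ by
\begin{equation}\label{core}
\max(\bar q^u,e^{-\gamma a^\circ})\,e^{-a^\circ}=\bar\varphi=\max(\bar q^s,e^{-\gamma b^\circ})\,e^{-b^\circ}.
\end{equation}
We call $I_j(a^\circ,b^\circ)$ the \emph{core} of $(j,\varphi)$. Its center $j$ divides it into a \emph{left part} and a \emph{right part}.

\begin{lem}\label{stop}
When the procedure stops, $a\le a^\circ+C$ and $b\le b^\circ+C$.
\end{lem}
\begin{proof}
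Consider a step at which $a$ increases. Then $\bar\varphi\le Co^+$ by \eqref{osc}, and $e^{-(1+\gamma)b}\le o^-\le o^+$. By \eqref{diam},
\[
o^+\le(\bar q^u+Ce^{-\gamma a})e^{-a}+Ce^{-a}(o^+)^{\gamma/(1+\gamma)}.
\]
By Young's inequality, the last term is at most $o^+/2+Ce^{-(1+\gamma)a}$. Hence $\bar\varphi\le C\max(\bar q^u,e^{-\gamma a})e^{-a}$, which gives $a\le a^\circ+C$. The proof for $b$ is the same.
\end{proof}

Let $a_j$, $b_j$ be the largest final values of $a$, $b$ over $\varphi\in\Phi_{\omega_j}$ (the initial values if this set is empty). For integers $m\ge0$, let $I_j^m=I_j(a_j+m,b_j+m)$, and let $H_j^m$ be the value of $H_j$ at the reference element of the corresponding cylinder. Put $\Delta_j^0=H_j^0$ and $\Delta_j^m=H_j^m-H_j^{m-1}$. Both $I_j^m$ and $\Delta_j^m$ are determined by the data on $I_j^m$, and $I_j^m$ does not depend on the arguments of $\Lambda$.

By \eqref{osc}, the relative variation of each $\varphi\in\Phi_{\omega_j}$ on the $m$-th cylinder is at most $C\epsilon_1e^{-m}$, where $C$ does not depend on $\epsilon_1$. For small $\epsilon_1$, no $\varphi$ vanishes there, so $1_{O_\ii}$ is constant on this connected set. By \eqref{diam} and the definition of $\Al$, $H_j$ varies on it by at most $C\epsilon_1^\alpha e^{-\alpha m}$. Fixing $\epsilon_1$ small enough, we get
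\begin{equation}\label{expand}
H_j=\sum_{m\ge0}\Delta_j^m,\qquad|\Delta_j^m|\le\Cs w_{\omega_j}e^{-\alpha m},
\end{equation}
with $C$ in place of $\Cs$ for $j=0$ and $j=n$.

\subsection{Renewal times}
Substitute \eqref{expand} in \eqref{formula}. This gives an absolutely convergent sum over configurations and sequences $(m_j)$. Call $I_j^{m_j}$ \emph{long} if it is not contained in $(j-M,j+M)$. Call an integer $k\in[M,n-M]$ a \emph{cut} if it belongs to no long interval. Its \emph{state} is the path $(\omega_{k-M},\dots,\omega_{k+M})$. Let $\Sigma$ be the set of all paths of $2M+1$ tiles.

For $j<k$, consider $\Delta_j^{m_j}$ multiplied by the indicator that $I_j^{m_j}$ is not a long interval containing $k$. This quantity depends only on $\eta$ and on the tiles up to time $k+M$. For $j\ge k$, the same quantity depends only on $\xi$ and on the tiles from time $k-M$ on. Moreover, whether an integer between two cuts $k<k'$ is itself a cut depends only on the intervals with $k\le j<k'$. So the sum factorizes once the cuts and their states are given.

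Explicitly, the factor $K^{\sigma,\sigma'}$ between consecutive cuts $k<k'$ is the sum of $\prod_{k\le j<k'}\Delta_j^{m_j}$. The sum runs over the paths on $[k-M,k'+M]$ which begin with $\sigma$ and end with $\sigma'$, and over the $(m_j)$ whose long intervals lie in $(k,k')$ and cover all the integers of $(k,k')$. This is a form in $N(k'-k)$ arguments, and it depends on the positions only through $k'-k$. The factor $K^{\inn,\sigma}$ before the first cut is defined likewise, with an integration in $\eta$. The factor $K^{\sigma,\out}$ after the last cut includes an integration in $\xi$, and $K^{\inn,\out}$ collects the terms with no cut. For numbers of arguments which do not occur, we set the forms equal to zero. This proves the identity in Proposition~\ref{renewal}.

We turn to the norms. Let $K$ be one of these forms. Renumber its paths as $\omega_0,\dots,\omega_n$, and average over the boundary values on which it does not depend. Its number of arguments is $Nn+O(NM)$. At most $2M+1$ factors $\Delta_j$ are absent, and the long intervals cover all the integers of $(M,n-M)$.

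Let $c$ be the measure on $[0,n]$ whose density is the minimum of the densities of $t\ell_u$ and $s\ell_s$. Thus $e^{-c[0,n]}w_{[0,n)}=\tilde w_{[0,n)}$. For $J\subset\{0,\dots,n\}$, let $\Omega_J$ be the union of the cores with center in $J$, and put
\[
Z(J)=\sum_{\omega_0\to\dots\to\omega_n}\int_B\tilde w_{[0,n)}\,e^{c(\Omega_J)}\,d\xi\,d\eta .
\]

\begin{prop}\label{Z}
If $N$ is large and $\epsilon$, $\delta$ are small, then $Z(J)\le C^{|J|+1}(\Cs\rho_1^N)^n$.
\end{prop}

Assume this for the moment. In each term of $K$, choose a minimal family of long intervals with the same union as all the long intervals, and let $J$ be the set of their centers. No point lies in three of them, and each contains a subinterval of $[-M,n+M]$ of length $M$. So $|J|\le2n/M+4$. Every point of $[M+1,n-M-1]$ is within distance $1$ of one of them, and $c(I_j^m\setminus I_j^0)\le(t+s)m$. With Lemma~\ref{stop}, we get
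\[
c[0,n]\le CM+\sum_{j\in J}\bigl(C+(t+s)m_j\bigr)+c(\Omega_J).
\]
Multiply the term by the exponential of the right side minus the left side, which is at least $1$. Then sum over all $(m_j)$, using \eqref{expand} and $t+s<\alpha$. This yields
\[
\|K\|\le C^M\Cs^n\sum_{|J|\le2n/M+4}C^{|J|}Z(J)\le C^M\bigl(\Cs C^{2/M}\rho_1^N\bigr)^n,
\]
since there are at most $2^{n+1}$ sets $J$. Choose $N$ so that $2\Cs\rho_1^N\le\rho^N$, and at the very end choose $M$ so that $C^{2/M}\le2$. Proposition~\ref{renewal} follows. The rest of this section proves Proposition~\ref{Z}.

\subsection{Blocks}\label{blocks}
A \emph{forward block} of a core $[l,r]$ with center $j$ is an interval $[l',y]$ with $l\le l'\le j<y\le r$. Its \emph{margin} is $[l',j]$. Suppose that a rule assigns a value $l'$ to each core and each $y$.

Let $U$ be the union of the right parts of a family of cores with centers in $J$. We cover $U$ greedily from right to left. Take the largest point $y$ which lies in some $(j,r]$, and take the corresponding block $[l',y]$. Then repeat with the points not exceeding $l'$. The resulting blocks cover $U$ up to finitely many points. They have disjoint interiors and distinct centers, so there are at most $|J|$ of them. Only the rightmost one can have $y>n$, and only the leftmost one can have $l'<0$.

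To a block we attach the integers $i=\max(0,\lceil l'\rceil)$, $j$ and $k=\min(n,\lfloor y\rfloor)$. We also record the rank of $\varphi$ in a fixed numbering of $\Phi_{\omega_j}$, and whether $l'<0$ or $y>n$. The list of these data is the \emph{shape} of the covering. As the integers form monotone sequences, there are at most $\Cs^nC^{|J|+1}$ shapes. It is therefore enough to bound the contribution of one shape.

We shall do this by summing over the tiles from right to left. The \emph{gaps} between the intervals $[i,k]$ cause no difficulty: by Lemma~\ref{sums} with $\Psi=1$, the sum of $w^+$ over all paths of length $L$ is at most $C\Cs^L$. For a block, we use the \emph{comparison points} $x'\in W^u_j$. If $y\le n$, these are the points at time $j$ of the orbits along $\omega_0,\dots,\omega_k$ with boundary values $(\xi_k,\eta)$, for $\xi_k\in B^u$. If $y>n$, the only comparison point is $x_j$. By \eqref{close},
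\begin{equation}\label{comp}
|x'-x_j|\le Ce^{-a},\qquad\text{where }a=\ell_u[j,y].
\end{equation}
Suppose that a quantity is at most $\Psi(x')$ at all comparison points, where $\Psi$ depends only on the shape, on $\eta$ and on $\omega_0,\dots,\omega_j$. If $y\le n$, we bound it by $\int\Psi(x')\,d\xi_k$, which involves neither $\xi$ nor the tiles after time $k$. If $y>n$, we use the integration in $\xi$ instead. In both cases, by Lemma~\ref{sums},
\begin{equation}\label{fwd}
\text{its sum over $\omega_{j+1},\dots,\omega_k$ with weight $w^+_{[j,k)}$ is at most }\Cs^{k-j}\int_{W^u_j}\Psi .
\end{equation}
\emph{Backward blocks} are defined and treated symmetrically.

\subsection{The bound with a fixed exponent}
\begin{proof}[Proof of Proposition~\ref{Z} in the setting of Theorem~\ref{thmB}]
Since $\rho_1>R_p$, for large $N$ and small $\epsilon$ we have
\[
\tilde w_v\le\Cs\rho_1^N(w^+_v)^{1/p}(w^-_v)^{1/p'}.
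\]
Here $\gamma=0$, so each core has $a^\circ=b^\circ=\log(1/\bar\varphi)$. Among the cores with center in $J$, let $U$ be the union of the right parts of those of type $u$. Let $V$ be the union of the left parts of those of type $s$.

If $[y,y']$ is a component of $U$, the cores of type $u$ centered in it lie in $[y'',y']$, where $\ell_s[y'',y]=\ell_u[y,y']$. So the union of the cores of type $u$ has $c$-measure at most $(t+s)\ell_u(U)$. Similarly, the union of those of type $s$ has $c$-measure at most $(t+s)\ell_s(V)$. With $\beta=(t+s)/\theta<1$, it follows in each of the four cases that
\[
c(\Omega_J)\le\beta\bigl(\ell_u(U)/p+\ell_s(V)/p'\bigr).
\]
H\"older's inequality gives $Z(J)\le(\Cs\rho_1^N)^n(Z^+)^{1/p}(Z^-)^{1/p'}$, where
\[
Z^+=\sum_\omega\int_Bw^+_{[0,n)}e^{\beta\ell_u(U)},\qquad Z^-=\sum_\omega\int_Bw^-_{[0,n)}e^{\beta\ell_s(V)}.
\]
Cover $U$ by forward blocks with $l'=j$. Then $\ell_u(U)$ is the sum of the numbers $a=\ell_u[j,y]$. Since $\bar\varphi\le e^{-a}$, \eqref{comp} gives $e^{\beta a}\le C|\varphi(x')|^{-\beta}$. By \eqref{fwd} and Lemma~\ref{trans}, each block contributes at most $C\Cs^{k-j}$, uniformly in the earlier tiles and in $\eta$. Hence $Z^+\le C^{|J|+1}\Cs^n$. The bound for $Z^-$ is symmetric.
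\end{proof}

\subsection{Tangencies}\label{tangent}
\begin{proof}[Proof of Proposition~\ref{Z} in the setting of Theorem~\ref{thmA}]
Choose $\beta\in(\tau,1)$ so close to $1$ that $R^*$ remains smaller than $\rho_1$ when $1-\tau$ is replaced with $\beta-\tau$. This is possible because $\lambda_{s,n}$ decays at most exponentially. For large $N$ and small $\epsilon$,
\begin{equation}\label{twoweights}
\tilde w_v\le\Cs\rho_1^Nw^+_v,\qquad\tilde w_v\,\nu_v^{\beta-\tau}\le\Cs\rho_1^Nw^-_v .
\end{equation}
Let $U$ and $V$ be the unions of the right parts and of the left parts of all cores with center in $J$. Thus $\Omega_J=U\cup V$.

\emph{First step: the margins.} Consider a core and a point $y>j$ in it, and put $a=\ell_u[j,y]\le a^\circ$. If $\gamma>0$, define $\chi\in[0,a]$ by $e^{-\gamma\chi}=\max(\bar q^u,e^{-\gamma a})$. If $\gamma=0$, let $\chi=a$. We define the margin and the \emph{gain} $h$ of the block by
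\[
\ell_s[l',j]=\min\bigl((1+\gamma)\chi,b^\circ\bigr),\qquad h=a+\gamma\chi .
\]
By \eqref{core}, $\bar\varphi\le e^{-h}\le e^{-(1+\gamma)\chi}$. We claim that
\begin{equation}\label{margin}
(1+\gamma)\chi-C\le\ell_s[l',j]\le(1+\gamma)\chi\le h .
\end{equation}
Only the first inequality needs proof. It is clear if $\gamma=0$, since then $b^\circ=a^\circ$, and it is clear if $\chi$ is bounded. If $\gamma>0$ and $\chi$ is large, then $\bar\varphi$ and $\bar q^u$ are small. As $0$ is a regular value of $\varphi$ and the slopes have norm at most $1/2$, this forces $\bar q^s\ge1/C$. Then $e^{-b^\circ}\le C\bar\varphi$ by \eqref{core}, which proves the claim. Margins and gains of backward blocks are defined symmetrically.

\emph{Second step: a covering inequality.} Cover $U$ by forward blocks and $V$ by backward blocks, as in Subsection~\ref{blocks}. Let $h^+$ and $h^-$ be the total gains of the two coverings. We show that
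\begin{equation}\label{cover}
c(\Omega_J)\le\tau\max(h^+,h^-).
\end{equation}
This statement is symmetric under time reversal, so we may assume $t\le s$. Let $\varpi=\gamma t/((1+\gamma)s)$. Write the restriction of $c$ to $\Omega_J$ as $c^++c^-$, where $c^+$ equals $c$ on $U\setminus V$, equals $\varpi c$ on $U\cap V$, and vanishes elsewhere.

The margin of a forward block lies in $V$. So the $c^+$-measure of the block is at most $ta+\varpi s(1+\gamma)\chi=th$. The margin of a backward block lies in $U$. If $b$ is the $\ell_s$-measure of the rest of this block, its $c^-$-measure is at most
\[
sb+(1-\varpi)t(1+\gamma)\chi\le(\tau-t)(b+\gamma\chi)=(\tau-t)h .
\]
The inequality is affine in $\chi\in[0,b]$. At $\chi=0$ it reads $s\le\tau-t$, and at $\chi=b$ it reduces to $2\gamma t\le\gamma(s+t^2/s)$. Since $c^+$ is carried by $U$ and $c^-$ by $V$, summing over the blocks proves \eqref{cover}.

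\emph{Third step: the sum over one block.} Fix a shape and one of its forward blocks. We show that
\begin{equation}\label{oneblock}
\text{the sum of $w^-_{[i,j)}w^+_{[j,k)}e^{\beta h}$ over $\omega_{i+1},\dots,\omega_k$ is at most }C\Cs^{k-i},
\end{equation}
uniformly in $\eta$ and in the earlier tiles. This is meant in the sense of \eqref{fwd}, and includes the integration in $\eta$ when $l'<0$.

Along $W^u_j$, the differential of $\varphi$ has norm $q^u$ and is $\gamma$-H\"older when $\gamma>0$. So \eqref{comp} gives, for every $\gamma$,
\[
|\varphi(x')|\le\bar\varphi+C(\bar q^u+e^{-\gamma a})e^{-a}\le Ce^{-h}.
\]
Let $\tilde x(\xi_j,\eta_i)$ be the last point of the orbit along $\omega_i,\dots,\omega_j$ with these boundary values. We shall find $\Psi$ such that $e^{\beta h}\le\Psi(x')$ and
\begin{equation}\label{sard}
\int_{W^u_j}\Psi\le C\int_B|\varphi(\tilde x(\xi_j,\eta_i))|^{-\beta}\,d\xi_j\,d\eta_i .
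\end{equation}
This is enough. Indeed, we first apply \eqref{fwd}. We then sum the right side of \eqref{sard} over $\omega_i,\dots,\omega_{j-1}$ with weight $w^-_{[i,j)}$, using the second part of Lemma~\ref{sums} on the vertical leaves. What remains is at most $C\Cs^{k-i}\sum_{\omega_j}\int_B|\varphi|^{-\beta}\le C\Cs^{k-i}$.

If $l'<0$, then $i=0$. We take $\Psi=C|\varphi|^{-\beta}$, and \eqref{sard} holds after integration in $\eta$.

Assume now that $l'\ge0$. Put $\nu=\nu_{[i,j)}$ and $\varsigma=\nu^{1/(1+\gamma)}$. By \eqref{margin}, $\varsigma$ equals $e^{-\chi}$ up to a factor $C^{\pm1}$, and $|\varphi(x')|\le C\nu$. Let $C_1$ be a large constant. If $a\le\chi+C_1$, which is always the case for $\gamma=0$, then $e^{\beta h}\le C\nu^{-\beta}$. If $a>\chi+C_1$, then $\bar q^u=e^{-\gamma\chi}$, and by \eqref{comp} the value $q^u(x')$ is within a factor $2$ of $\bar q^u$. We can thus take
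\[
\Psi=C\,1_{\{|\varphi|\le C\nu\}}\Bigl(\nu^{-\beta}+|\varphi|^{-\beta}\,1_{\{C^{-1}\varsigma^\gamma\le q^u\le C\varsigma^\gamma\}}\Bigr),
\]
where the second term is absent for $\gamma=0$.

To integrate the second term, cut $B^u$ into equal cubes whose side is a small constant times $\varsigma$. Consider a cube on which this term is not identically zero. By H\"older continuity of the derivative, one partial derivative of $\varphi|_{W^u_j}$ has modulus at least $\varsigma^\gamma/C$ on the whole cube. Also, $|\varphi|\le C\nu$ on the whole cube. Integrating first in the corresponding direction, we see that the mean of $|\varphi|^{-\beta}$ on the cube is at most $C\varsigma^{-(1+\gamma)\beta}=C\nu^{-\beta}$. After enlarging $C$, we obtain
\[
\int_{W^u_j}\Psi\le C\nu^{-\beta}\int_{W^u_j}1_{\{|\varphi|\le C\nu\}} .
\]
By \eqref{close}, the point of $W^u_j$ above $\xi_j$ is within $2\nu$ of $\tilde x(\xi_j,\eta_i)$, for every $\eta_i$. So if $|\varphi|\le C\nu$ at that point, then $\nu^{-\beta}\le C|\varphi(\tilde x(\xi_j,\eta_i))|^{-\beta}$. This proves \eqref{sard}, hence \eqref{oneblock}.

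Time reversal exchanges the two sides of a block, and also exchanges $w^+$ and $w^-$. The same bound, with the same weight $w^-_{[i,j)}w^+_{[j,k)}$, therefore holds for backward blocks when we sum from left to right.

\emph{Fourth step: conclusion.} For blocks of both kinds we have $h\ge\ell_s[i,j]$, so $e^{\tau h}\le\nu_{[i,j)}^{\beta-\tau}e^{\beta h}$. By \eqref{twoweights},
\[
\tilde w_{[i,k)}\,e^{\tau h}\le(\Cs\rho_1^N)^{k-i}\,w^-_{[i,j)}w^+_{[j,k)}\,e^{\beta h}.
\]
By \eqref{cover}, $e^{c(\Omega_J)}\le e^{\tau h^+}+e^{\tau h^-}$. For each of these two terms and each shape, we sum successively over blocks and gaps. We use \eqref{oneblock} on the blocks and the first inequality of \eqref{twoweights} on the gaps. There are at most $2|J|+1$ such pieces, and a piece of length $L$ contributes at most $C(\Cs\rho_1^N)^L$. Summing over shapes gives Proposition~\ref{Z}. This completes the proof of Theorems~\ref{thmA} and~\ref{thmB}.
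\end{proof}

\appendix
\section{Physical measures}\label{srb}

We prove Corollary~\ref{phys}, with $g=1/|\det DT|$. By \cite[Theorem 33]{BG1}, its conclusions hold if there is a Banach space $\HH$ of distributions supported in $X_0$ with the following properties.
\begin{enumerate}
\item Multiplication by $f\in C^\alpha(X)$ acts on $\HH$ with norm at most $C\|f\|_{C^\alpha}$.
\item $\HH\cap L_\infty$ is dense in $\HH$ and contains $1_{X_0}$.
\item $\Lp_g$ preserves $\HH\cap L_\infty$ and extends continuously to $\HH$, with essential spectral radius smaller than $1$.
\item If $u\in\HH$ is a limit of nonnegative functions of $\HH\cap L_\infty$ and is a measure, then this measure gives no mass to the discontinuity set of $T$.
\end{enumerate}
The space of Lemma~\ref{banach}, with $\rho<1$, has the first three properties. Let $u$ be as in the fourth. The functions $1-\chi_k$ of Section~\ref{space} are Lipschitz and nonnegative, and they equal $1$ outside $\bigcup O_i$. By mollification, their integrals against the measure are the numbers $u(1-\chi_k)$. These tend to $0$, because $1-\chi_k\rightharpoonup0$. Hence the measure is carried by $\bigcup O_i$, where $T$ is continuous.

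Finally, assume that $D^b_n$ is subexponential. Then $R_1\le\lambda^{-\min(t,s)}<1$. Under condition (1) of the corollary, apply Theorem~\ref{thmB} with $p=1$. Under condition (2), we have $R^*<1$ for small $t$ and $s$, and Theorem~\ref{thmA} applies. \qed

\begin{thebibliography}{99}

\bibitem{Ba1} V. Baladi, \textit{The quest for the ultimate anisotropic Banach space,} J. Stat. Phys. {\bf 166} (2017) 525--557.

\bibitem{Ba2} V. Baladi, \textit{Characteristic functions as bounded multipliers on anisotropic spaces,} Proc. Amer. Math. Soc. {\bf 146} (2018) 4405--4420.

\bibitem{BC} V. Baladi and R. Castorrini, \textit{Thermodynamic formalism for piecewise expanding maps in finite dimension,} arXiv:2304.05910.

\bibitem{BG1} V. Baladi and S. Gou\"ezel, \textit{Good Banach spaces for piecewise hyperbolic maps via interpolation,} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 26} (2009) 1453--1481; arXiv:0711.1960.

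\bibitem{BG2} V. Baladi and S. Gou\"ezel, \textit{Banach spaces for piecewise cone hyperbolic maps,} J. Mod. Dyn. {\bf 4} (2010) 91--137; arXiv:0907.1402.

\bibitem{BT} V. Baladi and M. Tsujii, \textit{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms,} Ann. Inst. Fourier {\bf 57} (2007) 127--154.

\bibitem{BCC} O. Butterley, G. Canestrari and R. Castorrini, \textit{Discontinuities cause essential spectrum on surfaces,} arXiv:2306.00484.

\bibitem{BCJ} O. Butterley, G. Canestrari and S. Jain, \textit{Discontinuities cause essential spectrum,} arXiv:2205.12607.

\bibitem{Ch} N. Chernov, \textit{Statistical properties of piecewise smooth hyperbolic systems in high dimensions,} Discrete Contin. Dynam. Systems {\bf 5} (1999) 425--448.

\bibitem{DL} M. Demers and C. Liverani, \textit{Stability of statistical properties in two-dimensional piecewise hyperbolic maps,} Trans. Amer. Math. Soc. {\bf 360} (2008) 4777--4814.

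\bibitem{Ki} A. Yu. Kitaev, \textit{Fredholm determinants for hyperbolic diffeomorphisms of finite smoothness,} Nonlinearity {\bf 12} (1999) 141--179.

\bibitem{Nu} R. D. Nussbaum, \textit{The radius of the essential spectrum,} Duke Math. J. {\bf 37} (1970) 473--478.

\bibitem{Ru} H. H. Rugh, \textit{The correlation spectrum for hyperbolic analytic maps,} Nonlinearity {\bf 5} (1992) 1237--1263.

\bibitem{Sa} O. Sarig, \textit{Subexponential decay of correlations,} Invent. Math. {\bf 150} (2002) 629--653.

\bibitem{Si} Ya. G. Sinai, \textit{Gibbs measures in ergodic theory,} Russian Math. Surveys {\bf 27} (1972), no.~4, 21--69.

\bibitem{Yo} L.-S. Young, \textit{Statistical properties of dynamical systems with some hyperbolicity,} Ann. of Math. {\bf 147} (1998) 585--650.

\end{thebibliography}
\end{document}
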